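\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Conv}{Conv}

\title[Symplectic models for all coadjoint orbits]{Symplectic models for all coadjoint orbits of a real semisimple Lie group}
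\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every coadjoint orbit of a real semisimple Lie group is symplectomorphic, equivariantly for a maximal compact subgroup $K$, to an explicit complex submanifold of the product of a coadjoint orbit of $K$ and a Hermitian vector space. For holomorphic orbits this is the theorem of McDuff and Deltour. For nilpotent orbits it is a symplectic version of the Kostant--Sekiguchi correspondence.
\end{abstract}

\maketitle

\section{Introduction}

This article describes the coadjoint orbits of a real semisimple Lie group as Hamiltonian manifolds for a maximal compact subgroup.

Throughout, $G$ is a connected real semisimple Lie group with finite center and $K$ is a maximal compact subgroup. We write $\g=\kk\oplus\pp$ for the Cartan decomposition, $\theta$ for the Cartan involution and $B$ for the Killing form. We put $(X,Y)=-B(X,\theta Y)$ and identify $\g^*$ with $\g$ by means of $-B$. The Kirillov--Kostant--Souriau form of an orbit $\Orb\subset\g$ is then
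\[
\Omega_{\Orb}|_y([X,y],[Y,y])=-B(y,[X,Y]),
\]
and the projection $y\mapsto y_{\kk}$ is a moment map for $K$.

McDuff \cite{mcduff} showed that a Hermitian symmetric space $G/K$ of noncompact type is symplectomorphic to $\pp$ with a constant form. Deltour \cite{deltour}, proving a conjecture of Paradan \cite{paradan}, showed that every holomorphic orbit $G\cdot\lambda$ is $K$-equivariantly symplectomorphic to the product $K\cdot\lambda\times\pp$. This product cannot serve as a model in general. If $G$ is simple, noncompact and not Hermitian, then $\pp$ has no $K$-invariant constant symplectic form, and if the stabilizer of $\lambda$ is not compact, then the dimension is wrong. We shall see that it belongs to a family of submanifolds of $K\cdot\lambda\times\pp_\C$ which provides a model for \emph{every} orbit.

Let us define this family. An element of $\g$ is called \emph{standard} if it can be written $x=\lambda+\sigma+n$, where $\lambda\in\kk$, $\sigma\in\pp$ and $n\in\g$ commute with each other, and
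\[
[h,n]=n\qquad\text{for } h:=\tfrac12[n,-\theta n]\in\pp .
\]
Thus $\lambda,\sigma,n$ are the elliptic, hyperbolic and nilpotent parts of $x$. Every orbit contains a standard element (Lemma \ref{lem:standard}). The element $\hat n:=n_\pp+ih$ of $\pp_\C$ is the Kostant--Sekiguchi partner of $n$. Let $L\subset K_\C$ be the complexification of the stabilizer $K_\lambda$, and let $W\subset\pp_\C$ be the sum of the eigenspaces of $\ad(i\lambda)$ with positive eigenvalue. We set
\[
M_x:=\bigl\{(k\cdot\lambda,\,k\cdot\zeta)\ \big|\ k\in K,\ \zeta\in L\cdot(\sigma+\hat n)+W\bigr\}\ \subset\ K\cdot\lambda\times\pp_\C .
\]
This is a locally closed complex submanifold. We give $\pp_\C$ the flat K\"ahler form $\Omega_{\pp_\C}(a+ib,a'+ib')=(a,b')-(b,a')$, and we denote by $\Omega_{M_x}$ the restriction to $M_x$ of $\Omega_{K\cdot\lambda}\oplus\Omega_{\pp_\C}$. It is a K\"ahler form, with moment map
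\[
\Phi_{M_x}(\eta,a+ib)=\eta+[b,a].
\]

\begin{thm}\label{thm:main}
Let $\Orb$ be any coadjoint orbit of $G$, and let $x\in\Orb$ be standard. There is a $K$-equivariant diffeomorphism $\Psi:\Orb\to M_x$ such that $\Psi^*\Omega_{M_x}=\Omega_\Orb$ and $\Phi_{M_x}(\Psi(y))=y_\kk$ for all $y\in\Orb$.
\end{thm}

\begin{rem}
Let $x=\lambda$ be holomorphic. This means that $W$ is the $(-i)$-eigenspace of $\ad z_0$ in $\pp_\C$, for an element $z_0$ of the center of $\kk$ with $(\ad z_0)^2=-1$ on $\pp$. Then $M_\lambda=K\cdot\lambda\times W$. The isomorphism $X\mapsto(X+i[z_0,X])/\sqrt2$ from $\pp$ to $W$ pulls the flat form back to $(X,[z_0,Y])$. So we recover \cite[Theorem 1.1]{deltour}.
\end{rem}

Two other cases deserve to be stated separately.

\begin{cor}\label{cor:elliptic}
For every $\lambda\in\kk$, regular or not, the elliptic orbit $G\cdot\lambda$ is $K$-equivariantly symplectomorphic to the vector subbundle $K\times_{K_\lambda}W$ of $K\cdot\lambda\times\pp_\C$, by a map that sends each $\eta\in K\cdot\lambda$ to $(\eta,0)$.
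\end{cor}

\begin{cor}\label{cor:nilpotent}
Every nilpotent orbit $G\cdot n$ is $K$-equivariantly symplectomorphic to the corresponding orbit $K_\C\cdot\hat n\subset\pp_\C$, endowed with the restriction of the flat form.
\end{cor}

The theorem also extends to all orbits the equality of moment polyhedra stated in \cite[Corollary 1.2]{deltour}, which is due to Nasrin and Paradan.

\begin{cor}\label{cor:image}
The projection of $G\cdot x$ on $\kk$ is
\[
K\cdot\bigl\{\lambda+[b,a]\ \big|\ a+ib\in L\cdot(\sigma+\hat n)+W\bigr\}.
\]
Moreover, the Liouville measures of $G\cdot x$ and $M_x$ have the same direct image on $\kk$.
\end{cor}

Apart from \cite{mcduff,deltour}, the closest earlier results are the following. Hyperbolic orbits are symplectomorphic to cotangent bundles of real flag manifolds, see \cite{abb}. Vergne \cite{vergne95} obtained from Kronheimer's work \cite{kron2} a $K$-equivariant diffeomorphism $G\cdot n\to K_\C\cdot\hat n$. It takes $\Omega_{G\cdot n}$ to a K\"ahler form \cite{brylinski}, but this form comes from Nahm's equations, is not the flat one, and is explicitly known only in special cases. Biquard \cite{biquardKSV} extended Vergne's construction to all orbits; see also \cite[Section 3]{bielawski}. For nilpotent orbits of complex groups, the equality of measures in Corollary \ref{cor:image} is due to Vergne \cite{vergne98}. To our knowledge, Corollaries \ref{cor:elliptic} and \ref{cor:nilpotent} are both new in this generality.

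The proof compares two K\"ahler forms on $M_x$: the one given by Nahm's equations, and $\Omega_{M_x}$. The Moser argument of \cite{deltour} needs proper moment maps. It cannot be applied when $n\ne0$, since a trajectory could then reach $\overline{M_x}\setminus M_x$ in finite time. We get around this by constructing a third K\"ahler form, which agrees alternately with the two given ones on a sequence of shells. The resulting symplectomorphism depends on choices, and we do not claim that it extends to the closure of the orbit.

Section \ref{sec:prelim} collects the algebraic facts we need. Section \ref{sec:moser} contains the Moser theorem, which is our main tool. In section \ref{sec:nahm} we transport $\Omega_\Orb$ to a K\"ahler form on $M_x$. In section \ref{sec:proof} we show that this form has a potential that is bounded on bounded sets, and we conclude.

\section{Preliminaries}\label{sec:prelim}

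\subsection{Conventions}

The center of $G$ acts trivially on everything considered, so we assume that $G$ is adjoint. We extend the inner product of $\g$ to a Hermitian product on $\g_\C$, whose real part is still written $(\cdot,\cdot)$, and we identify $Y\in\g_\C$ with the matrix $\ad Y$. Then $(Y,Z)=\re\tr(YZ^*)$. The elements of $\kk$ are skew-Hermitian and those of $\pp$ are Hermitian. The groups $G$ and $K_\C$ consist of matrices of determinant one, and $g\cdot Y=gYg^{-1}$.

If $K$ acts on a manifold $M$, the vector field generated by $X\in\kk$ is denoted by $X_M$. A moment map for an invariant closed $2$-form $\omega$ is an equivariant map $\Phi:M\to\kk$ with $\imath(X_M)\omega=d(\Phi,X)$. On a complex manifold we put $d^cf=-df\circ J$. If $K$ acts holomorphically and $f$ is invariant, then $dd^cf$ has the moment map $\mu_f$ defined by
\[
(\mu_f,X)=-d^cf(X_M)=df(JX_M).
\]
For example $\Omega_{\pp_\C}=dd^c\frac14|\zeta|^2$, and the associated moment map is $a+ib\mapsto[b,a]$.

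\subsection{Standard elements}

If $x=\lambda+\sigma+n$ is standard, then
\begin{equation}\label{eq:triple}
[n_\kk,n_\pp]=h,\qquad[h,n_\pp]=n_\kk,\qquad[h,n_\kk]=n_\pp,
\end{equation}
and these three elements commute with $\lambda$ and $\sigma$. It follows that $[in_\kk,\hat n]=\hat n$ and $[\hat n,\hat n^*]=2in_\kk$. By the representation theory of $\mathfrak{sl}_2$, the centralizer of $\hat n$ is contained in the sum of the nonnegative eigenspaces of $\ad(in_\kk)$.

\begin{lem}\label{lem:standard}
\emph{(a)} Every orbit of $G$ in $\g$ contains a standard element.

\emph{(b)} Let $\lambda\in\kk$, and let $\zeta\in\pp_\C$ commute with $\lambda$ and have real eigenvalues. Then $\zeta\in L\cdot(\sigma+\hat n)$ for some standard element $\lambda+\sigma+n$.
\end{lem}

\begin{proof}
(a) Conjugate the semisimple part into a $\theta$-stable Cartan subalgebra, so that it becomes $\lambda+\sigma$. Its centralizer is reductive and $\theta$-stable. In such an algebra every $\mathfrak{sl}_2$-triple is conjugate to a Cayley triple \cite[Section 9.4]{cm}.

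(b) We apply \cite{kr} to the centralizer of $\lambda$. The Jordan components of $\zeta$ lie in $\pp_\C$. The semisimple one is $L$-conjugate to an element $\sigma$ of the complexification of an abelian subspace of $\pp$. Since its eigenvalues are real, $\sigma\in\pp$. The surjectivity of the Kostant--Sekiguchi correspondence \cite[Section 9.5]{cm} for the centralizer of $\lambda+\sigma$ then brings the nilpotent component to the form $\hat n$.
\end{proof}

\subsection{The manifold $M_x$}\label{subsec:model}

Fix a standard $x$, and put $\zeta_0=\sigma+\hat n$ and $M=M_x$. Let $\qq$, $\uu$ and $\uu^-$ be the sums of the nonnegative, positive and negative eigenspaces of $\ad(i\lambda)$ in $\kk_\C$. Let $Q=LU$ be the parabolic subgroup of $K_\C$ with Lie algebra $\qq$. The identification $K\cdot\lambda=K_\C/Q$ makes $\Omega_{K\cdot\lambda}$ a K\"ahler form, and defines the action of $K_\C$ on $K\cdot\lambda\times\pp_\C$ that we shall use.

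The set $L\cdot\zeta_0+W$ is $Q$-stable. Hence $M=K_\C\times_Q(L\cdot\zeta_0+W)$ is a smooth, connected, locally closed subvariety, stable under $K_\C$. Note that $M_{k\cdot x}=M_x$ for $k\in K$. Let $Z$ be the stabilizer of $\zeta_0$ in $L$. The map
\begin{equation}\label{eq:p}
p:K_\C\times W\to M,\qquad p(g,w)=g\cdot(\lambda,\zeta_0+w),
\end{equation}
is a holomorphic principal bundle for the group $ZU$, acting by $z(g,w)=(gz^{-1},z\cdot(\zeta_0+w)-\zeta_0)$.

Points of $M$ are written $(\eta,\zeta)$, with $\zeta=a+ib$. The matrix $\zeta$ always has the same characteristic polynomial as $\sigma$. We denote by $\omega$ the pull-back of $\Omega_{K\cdot\lambda}$ to $M$, so that $\Omega_M=\omega+dd^c\frac14|\zeta|^2$.

\begin{lem}\label{lem:barrier}
There is a smooth $K$-invariant function $u$ on $M$ such that $dd^cu\geq-C\omega$ for some constant $C$, the map $\mu_u$ is bounded, and the sets $\{|\zeta|\le R,\ u\ge-R\}$ are compact.
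\end{lem}

\begin{proof}
If $M$ is closed, take $u=0$. Otherwise, embed $K_\C/Q$ equivariantly in a projective space $\mathbb P(E)$. The closed $K_\C$-stable subvariety $\overline M\setminus M$ of $\mathbb P(E)\times\pp_\C$ is defined by finitely many polynomials on $E\times\pp_\C$, homogeneous of a common degree $m$ on $E$. Their translates span a finite-dimensional space. So $\overline M\setminus M$ is the zero set of an equivariant polynomial map $f$, homogeneous of degree $m$ on $E$, with values in a finite-dimensional representation of $K_\C$. Using $K$-invariant Hermitian norms, put
\[
u([v],\zeta)=\log|f(v,\zeta)|^2-m\log|v|^2 .
\]
The first term is plurisubharmonic, which gives the lower bound for $dd^cu$. By equivariance, $|du(JX_M)|$ is at most a constant times $|X|$. Finally, $e^u$ is continuous on $\overline M$ and vanishes exactly on $\overline M\setminus M$.
\end{proof}

\section{A Moser theorem without properness}\label{sec:moser}

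In this section $M$ is any complex manifold on which $K$ acts holomorphically, and $\omega$ is an invariant closed real $(1,1)$-form with moment map $\Phi$. By a \emph{potential} we mean a smooth invariant function $\varphi$ such that $\omega_\varphi:=\omega+dd^c\varphi$ is K\"ahler. The form $\omega_\varphi$ has the moment map $\Phi_\varphi:=\Phi+\mu_\varphi$.

\begin{thm}\label{thm:moser}
Let $\varphi_0,\varphi_1,\varphi_2$ be potentials and let $r:M\to[0,\infty)$ be continuous and invariant. For $m\in M$, let $\Conv(m)$ be the convex hull of the three points $\Phi_{\varphi_j}(m)$. Assume that, for every $R>0$,
\begin{enumerate}
\item $\varphi_1-\varphi_0$ is bounded on $\{r\le R\}$,
\item the set $\{r\le R,\ \varphi_2-\varphi_0\ge-R\}$ is compact,
\item $r$ is bounded on the set of points $m$ such that $\Conv(m)$ meets the ball of center $0$ and radius $R$.
\end{enumerate}
Then there is a $K$-equivariant diffeomorphism $\Psi$ of $M$ with $\Psi^*\omega_{\varphi_0}=\omega_{\varphi_1}$ and $\Phi_{\varphi_0}\circ\Psi=\Phi_{\varphi_1}$.
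\end{thm}

The conservation of the moment map along a Moser flow is used here as in \cite{kt,deltour}, but it only controls $r$. The remaining ends of $M$ are handled by regularized maxima, a standard device in pluripotential theory \cite[Lemma I.5.18]{demailly}. The back-and-forth construction is in the spirit of \cite{eg}.

\begin{proof}
We construct potentials $\psi_0=\varphi_0,\psi_1,\psi_2,\dots$, constants $c_\ell$, and invariant compact sets $C_\ell\subset\operatorname{int}C_{\ell+1}$ exhausting $M$, with the following properties. Here $j(\ell)\in\{0,1\}$ is the parity of $\ell$.
\begin{enumerate}
\item[(i)] $\psi_{\ell+1}=\psi_\ell$ in a neighborhood of $C_\ell$.
\item[(ii)] For every $R$, the equality $\psi_\ell=\varphi_{j(\ell)}-c_\ell$ holds on $\{r\le R\}$ outside a compact set. For $R=\ell$, this compact set can be taken inside $\operatorname{int}C_\ell$.
\item[(iii)] For all $m$, the distance from $\Phi_{\psi_\ell}(m)$ to $\Conv(m)$ is at most $1-2^{-\ell}$.
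\end{enumerate}
Take $c_0=0$ and $C_0=\emptyset$. Suppose that $\psi_\ell$ and $C_\ell$ are constructed, and let $j=j(\ell+1)$. Choose a smooth invariant function $\chi:M\to[0,1]$, equal to $0$ near $C_\ell$ and to $1$ outside a compact set. For $0<\delta<1$ put
\[
\psi'=\psi_\ell+\delta\chi\,(\varphi_2-\psi_\ell).
\]
If $\delta$ is small, then $\psi'$ is a potential. This holds by continuity on the support of $1-\chi$, and by convexity outside it. We have
\[
\Phi_{\psi'}=(1-\delta\chi)\Phi_{\psi_\ell}+\delta\chi\,\Phi_{\varphi_2}+\delta(\varphi_2-\psi_\ell)\mu_\chi .
\]
The last term has compact support, so we may assume that its norm is at most $2^{-\ell-1}$. By (ii) and hypothesis (1), the functions $\psi_\ell-\varphi_0$ and $\varphi_j-\varphi_0$ are bounded on each set $\{r\le R\}$. On such a set we therefore have $\psi'-\varphi_j=\delta(\varphi_2-\varphi_0)+O(1)$. By hypothesis (2), this tends to $-\infty$ outside the compact subsets of $\{r\le R\}$.

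Choose $c_{\ell+1}$ such that $f:=\psi'-\varphi_j+c_{\ell+1}$ is at least $2$ on $C_\ell$. Let $\tau$ be a smooth convex function with $\tau(s)=\max(s,0)$ for $|s|\ge1$, and put
\[
\psi_{\ell+1}=\varphi_j-c_{\ell+1}+\tau(f).
\]
Since $0\le\tau'\le1$ and $\tau''\ge0$, the formulas
\begin{align*}
\omega_{\psi_{\ell+1}}&=\tau'(f)\,\omega_{\psi'}+(1-\tau'(f))\,\omega_{\varphi_j}+\tau''(f)\,df\wedge d^cf,\\
\Phi_{\psi_{\ell+1}}&=\tau'(f)\,\Phi_{\psi'}+(1-\tau'(f))\,\Phi_{\varphi_j}
\end{align*}
show that $\psi_{\ell+1}$ is a potential satisfying (iii). It equals $\psi'=\psi_\ell$ near $C_\ell$, and it equals $\varphi_j-c_{\ell+1}$ wherever $f\le-1$. Hence (i) and (ii) hold if $C_{\ell+1}$ is chosen large enough.

By (i), the sequence $\psi_\ell$ is locally stationary. Its limit $\psi$ is a potential, and $\Phi_\psi(m)$ is within distance $1$ of $\Conv(m)$. It now suffices to prove that, for $j=0$ and $j=1$, the Moser flow from $\omega_{\varphi_j}$ to $\omega_\psi$ is complete and preserves moment maps.

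Put $f=\psi-\varphi_j$, $\omega_t=\omega_{\varphi_j+tf}$ and $\Phi_t=\Phi_{\varphi_j+tf}$ for $t\in[0,1]$. Define an invariant vector field $V_t$ by $\imath(V_t)\omega_t=-d^cf$. Then $L_{V_t}\omega_t+\frac d{dt}\omega_t=0$. Along an integral curve $m_t$ we have
\[
\frac d{dt}\bigl(\Phi_t(m_t),X\bigr)=-d^cf(X_M)+\omega_t(X_M,V_t)=0 .
\]
Consider a maximal integral curve through a point $m$ at any time $t_0\in[0,1]$. The constant vector $\Phi_t(m_t)$ is within distance $1$ of $\Conv(m_t)$, so $r$ is bounded on the curve by hypothesis (3). Choose $\ell$ of parity $j$, so large that $r<\ell$ on the curve and $m\in\operatorname{int}C_\ell$. By (i) and (ii), $f$ is constant near each point of $\partial C_\ell\cap\{r<\ell\}$. Such a point is a zero of $V_t$ for all $t$, so the curve cannot reach it. The curve therefore stays in the compact set $C_\ell$, and it is defined on all of $[0,1]$.
\end{proof}

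\section{The K\"ahler structure of an orbit}\label{sec:nahm}

We return to the notation of paragraph \ref{subsec:model}, and put $\Orb=G\cdot x$.

\begin{thm}\label{thm:kahler}
There is a $K$-equivariant diffeomorphism $F:M\to\Orb$ such that $F^*\Omega_\Orb$ is a K\"ahler form, $F(\eta,a+ib)_\pp=a$, and $F(\lambda,\zeta_0)=x$.
\end{thm}

In substance this result belongs to Kronheimer, Vergne, Biquard and Kovalev \cite{kron1,kron2,vergne95,biquard,kovalev,biquardKSV}. We need it in this precise form, and for a complex structure which is not generic in the hyperk\"ahler family, so we give a proof. The method is that of Donaldson \cite{donaldson} and Kronheimer.

\subsection{Nahm's equations}

Let $A=(\kappa,\xi,a,b)$ be a smooth map from $[0,\infty)$ to $\kk^2\times\pp^2$, and put $\nabla=\frac d{dt}+\ad\kappa$. We call $A$ a \emph{solution} if
\begin{equation}\label{eq:nahm}
\nabla\xi=[a,b],\qquad\nabla a=[\xi,b],\qquad\nabla b=[a,\xi].
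\end{equation}
Paths in $K$ act on solutions as gauge transformations. Since $\kappa$ can be gauged away, a solution is determined, up to gauge transformations equal to $1$ at $t=0$, by its \emph{initial value} $(\xi,a,b)(0)$. By \eqref{eq:triple},
\[
A_x(t)=(0,\lambda,\sigma,0)+\frac1{1+t}\,(0,n_\kk,n_\pp,h)
\]
is a solution. Let $\cL^1$ and $\cL^2$ be the Lebesgue spaces for the measure $(1+t)\,dt$. A solution is \emph{of type $x$} if it is gauge equivalent to a solution $A$ with $A-A_x\in\cL^2$.

We regard $A$ as a pair $(\alpha,\beta)$ in two different ways. Each comes with a group $H$, whose Lie algebra is $\mathfrak h=\kk\oplus\s$, and with some auxiliary data:
\[
\begin{array}{c|ccccccc}
&H&\s&\alpha&\beta&v_0&W_0&g_0(t)\\ \hline
\text{(R)}&G&\pp&\kappa+b&\xi+a&x&0&(1+t)^{-h}\\
\text{(C)}&K_\C&i\kk&\kappa+i\xi&a+ib&\zeta_0&W&e^{-it\lambda}(1+t)^{-in_\kk}
\end{array}
\]
In both readings, \eqref{eq:nahm} is equivalent to
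\[
\dot\beta+[\alpha,\beta]=0,\qquad\cR(A):=\dot\alpha+\dot\alpha^*+[\alpha,\alpha^*]+[\beta,\beta^*]=0,
\]
and $\cR(A)$ takes its values in $\s$. The pairs satisfying the first equation are the pairs $A(g,v):=(-\dot gg^{-1},g\cdot v)$, where $g$ is a path in $H$, and $v\in\g$ in (R), $v\in\pp_\C$ in (C). In both readings $A_x=A(g_0,v_0)$. For $w\in W_0$, the vector $g_0(t)\cdot w$ decays exponentially.

A pair $A=A(g,v)$ defines four derivations of the algebra of matrix-valued functions:
\[
\partial_1=\tfrac d{dt}+\ad\alpha,\quad\partial_2=\ad\beta,\quad\partial_1'=\tfrac d{dt}-\ad\alpha^*,\quad\partial_2'=-\ad\beta^* .
\]
They satisfy $(\partial_jX)^*=\partial_j'(X^*)$. If $\gamma$ is a path in $H$ and $P=\gamma^*\gamma$, a direct computation gives Donaldson's identity
\begin{equation}\label{eq:donaldson}
\gamma^{-1}\,\cR(A(\gamma g,v))\,\gamma=\cR(A)-\sum_j\partial_j(P^{-1}\partial_j'P).
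\end{equation}
Suppose that $A(\gamma g,v)$ is a solution. Multiplying by $P$ and taking the trace, we obtain
\begin{equation}\label{eq:trace}
(\tr P)''=\tr(P\,\cR(A))+\sum_j|(\partial_jP)P^{-1/2}|^2,\qquad(\log\tr P)''\ge-|\cR(A)| .
\end{equation}
The inequality follows from the equality, because $|(\tr P)'|^2=|\tr\partial_1P|^2\le|(\partial_1P)P^{-1/2}|^2\tr P$.

We shall use two elementary facts. Let $f$ be a real function with $f''\ge q-q'$, where $q,q'\ge0$ and $q'\in\cL^1$.
\begin{enumerate}
\item[(E1)] If $f$ is defined on $[0,T]$, then $f\le\max(f(0),f(T))+\int_0^\infty tq'\,dt$.
\item[(E2)] If $f$ is bounded and $C^1$ on $[0,\infty)$, then $q\in\cL^1$.
\end{enumerate}
Indeed, $\tilde f(t)=f(t)+\int_t^\infty(s-t)q'(s)\,ds$ is convex, with $\tilde f''\ge q$. If it is bounded, then $\int_0^\infty(1+t)\tilde f''=\tilde f(0)-\tilde f(\infty)-\tilde f'(0)$.

We call a path $\gamma$ in $H$ \emph{tempered} if $\log|\gamma(t)|=o(t)$. Since determinants are equal to one, tempered paths form a group, and so do bounded paths.

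\begin{lem}\label{lem:unique}
Suppose that $A(g,v)$ and $A(\gamma g,v)$ are solutions, that $\gamma$ is tempered and that $\gamma(0)=1$. Then $\gamma$ takes its values in $K$. In particular the two solutions have the same initial value.
\end{lem}

\begin{proof}
By \eqref{eq:trace}, $\log\tr P$ is convex. It is $o(t)$, hence nonincreasing. So $\tr P\le\tr 1$, while $\det P=1$. The arithmetic-geometric inequality gives $P=1$.
\end{proof}

\subsection{Existence and smooth dependence}

Let $A$ be a solution. In both readings,
\[
\Delta:=-\sum_j\partial_j\partial_j'=-\sum_j\partial_j'\partial_j=-\nabla^2-(\ad\xi)^2+(\ad a)^2+(\ad b)^2 .
\]
This operator preserves the $\kk$-valued and the $\pp$-valued functions. Let $\cB$ be the Banach space of matrix-valued functions $X\in W^{2,1}_{\mathrm{loc}}([0,\infty))$ such that $X$ is bounded, the functions $\partial_jX$ and $\partial_j'X$ are in $\cL^2$, and $\Delta X\in\cL^1$. By the Leibniz rule, multiplication is a continuous bilinear map on $\cB$. Hence the exponential is a smooth map from $\cB$ to itself.

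\begin{lem}\label{lem:linear}
Let $f\in\cL^1$ and let $X_0$ be a matrix. There is a unique $X\in\cB$ with $\Delta X=f$ and $X(0)=X_0$. If the data take their values in $\s$ or in $\mathfrak h$, so does $X$.
\end{lem}

\begin{proof}
We have
\[
\tfrac12(|X|^2)''=|\nabla X|^2+|[\xi,X]|^2+|[a,X]|^2+|[b,X]|^2-(\Delta X,X),
\]
and therefore $|X|''\ge-|\Delta X|$ in the sense of distributions. A bounded convex function on $[0,\infty)$ is nonincreasing, which gives uniqueness. By (E1), the Dirichlet problem on $[0,T]$ with $X(T)=0$ has a unique solution, bounded independently of $T$. A subsequence converges to a bounded solution on $[0,\infty)$. It belongs to $\cB$ by (E2) applied to $|X|^2$. The construction can be carried out within $\s$ or $\mathfrak h$.
\end{proof}

\begin{lem}\label{lem:exist}
Let $(g_1,w)\in H\times W_0$ and $v=v_0+w$.

\emph{(a)} There is a solution $A=A(g,v)$ such that $g(0)=g_1$ and $gg_0^{-1}$ is bounded. It is of type $x$, and its initial value $S(g_1,w)$ depends only on $(g_1,w)$.

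\emph{(b)} The map $S$ is smooth and $K$-equivariant.

\emph{(c)} Let $A$ be any solution as in \emph{(a)}, and let $(X_0,w')\in\mathfrak h\times W_0$. Let $X\in\cB$ satisfy $\Delta X=[\beta^*,g\cdot w']$ and $X(0)=X_0$, and put
\[
\delta A=(\delta\alpha,\delta\beta)=(-\partial_1X,\ -\partial_2X+g\cdot w')\in\cL^2 .
\]
Then $\delta A$ satisfies the linearization of \eqref{eq:nahm} and the equation
\begin{equation}\label{eq:coulomb}
\nabla\delta\kappa+[\xi,\delta\xi]-[a,\delta a]-[b,\delta b]=0 .
\end{equation}
Moreover $(\delta\xi,\delta a,\delta b)(0)=\frac d{d\varepsilon}S(e^{\varepsilon X_0}g_1,w+\varepsilon w')|_{\varepsilon=0}$.
\end{lem}

\begin{proof}
(a) The pair $\bar A=A(g_0,v)$ is exponentially close to $A_x$, and $\cR(\bar A)$ decays exponentially. The equation $\cR(A(g,v))=0$ is the Euler--Lagrange equation of the action $\int(|\alpha+\alpha^*|^2+2|\beta|^2)\,dt$. This is a kinetic energy plus a nonnegative potential, for the path $Kg(t)$ in the complete Riemannian manifold $K\backslash H$. So there is a smooth minimizer $g=\gamma g_0$ on $[0,T]$ with $\gamma(0)=g_1$ and $\gamma(T)=1$. By \eqref{eq:trace} for $\bar A$ and by (E1), the matrix $P=\gamma^*\gamma$ is bounded independently of $T$. The action on $[0,1]$ is then bounded, by minimality. So is the initial velocity, by conservation of energy. A subsequence therefore converges to a solution on $[0,\infty)$ with $P$ bounded.

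By \eqref{eq:trace} and (E2), $\partial_jP\in\cL^2$. After a gauge transformation we may assume that $\gamma=P^{1/2}$ for $t\ge1$. The identity $\partial_jP=(\partial_j\gamma)\gamma+\gamma\,\partial_j\gamma$ then gives $\partial_j\gamma\in\cL^2$, since $\gamma$ is positive with bounded inverse. As
\[
A-\bar A=-\bigl((\partial_1\gamma)\gamma^{-1},(\partial_2\gamma)\gamma^{-1}\bigr),
\]
the solution $A$ is of type $x$. The last assertion follows from Lemma \ref{lem:unique}.

(b) Equivariance is clear. Fix $A$ as in (a), and note that $\beta$ is bounded. For $\s$-valued $s\in\cB$ and $w'\in W_0$, consider the map
\[
(s,w')\longmapsto\bigl(\cR(A(e^sg,v+w')),\ s(0)\bigr)\in\cL^1([0,\infty),\s)\times\s .
\]
For $w'=0$ and $P=e^{2s}$, formula \eqref{eq:donaldson} shows that the first component is
\[
e^s\Bigl(P^{-1}\Delta P+\sum_jP^{-1}(\partial_jP)P^{-1}(\partial_j'P)\Bigr)e^{-s}.
\]
The remaining terms are polynomials in $e^{\pm s}$, $\beta$, $g\cdot w'$ and their adjoints, and each contains an exponentially decaying factor. So the map is smooth. Its derivative in $s$ at the origin is $s\mapsto(2\Delta s,s(0))$, which is invertible by Lemma \ref{lem:linear}.

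By the implicit function theorem, the equation $\cR=0$ defines $s$ as a smooth function of $(s(0),w')$ near the origin. The path $s$ is smooth, since $e^{2s}$ solves an ordinary differential equation with smooth coefficients. The corresponding solution has initial value $S(e^{s(0)}g_1,w+w')$, and this depends smoothly on $s(0)$, $\dot s(0)$ and $w'$. Together with equivariance, this proves (b).

(c) The variation $\delta A$ is the derivative of $A(e^{\varepsilon X}g,v+\varepsilon w')$, so it satisfies the linearization of $\dot\beta+[\alpha,\beta]=0$. The equation imposed on $X$ says that $E:=\partial_1'\delta\alpha+\partial_2'\delta\beta$ vanishes. Now $E+E^*$ is the linearization of $\cR$, and in both readings the $\kk$-component of $E$ is the left side of \eqref{eq:coulomb}. Finally, the $\s$-component of $X$ is the derivative of the implicit function $s$, by Lemma \ref{lem:linear}, and the $\kk$-component acts as a gauge transformation. This gives the last formula.
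\end{proof}

\subsection{The bijection}

We say that a solution is \emph{attached to $y\in\g$} if, in the reading (R), it is $A(g,y)$ with $g(0)=1$ and $g$ tempered. We say that it is \emph{attached to $(k\cdot\lambda,\zeta)$} if, in the reading (C), it is $A(g,\zeta)$ with $g(0)=1$ and $g(t)ke^{it\lambda}$ tempered. By Lemma \ref{lem:unique}, two solutions attached to the same point have the same initial value.

The solution of Lemma \ref{lem:exist}(a) can be written $A(gg_1^{-1},g_1\cdot v)$. In (R) it is attached to $g_1\cdot x$. In (C) it is attached to $p(g_1,w)$, because $e^{-it\lambda}qe^{it\lambda}$ is bounded for $t\ge0$ when $q\in Q$. Hence $S$ descends to smooth equivariant maps
\[
S_R:\Orb\to\kk\times\pp^2,\qquad S_C:M\to\kk\times\pp^2 .
\]
The first has the form $y\mapsto(y_\kk,y_\pp,*)$, and the second has the form $(\eta,a+ib)\mapsto(*,a,b)$.

\begin{lem}\label{lem:type}
If a solution is of type $x$ and of type $x'$, then $x'\in K\cdot x$.
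\end{lem}

\begin{proof}
Put $x_s=\lambda+\sigma$ and $x_s'=\lambda'+\sigma'$. A function $f\in\cL^2$ satisfies $\liminf_{t\to\infty}t|f(t)|=0$. Looking at $\xi+a$, we find positive numbers $\varepsilon_j\to0$ and elements $k_j\in K$ such that
\[
k_j\cdot(x_s+\varepsilon_jn)=x_s'+\varepsilon_jn'+o(\varepsilon_j).
\]
After passing to a subsequence and replacing $x$ by a $K$-conjugate, we may assume that $k_j\to1$ and $x_s=x_s'$. Write $k_j=e^{X_j}l_j$, where $l_j$ fixes $x_s$, $l_j\to1$, and $X_j\to0$ is orthogonal to the centralizer of $x_s$. Since $k_j\cdot x_s-x_s=O(\varepsilon_j)$, we have $X_j=O(\varepsilon_j)$. Therefore $[X_j,x_s]+\varepsilon_j(n-n')=o(\varepsilon_j)$. The matrix $x_s$ is normal, so $[X_j,x_s]$ is orthogonal to its centralizer. Hence $n=n'$.
\end{proof}

\begin{lem}\label{lem:bijection}
The maps $S_R$ and $S_C$ are bijections onto the set of initial values of solutions of type $x$.
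\end{lem}

\begin{proof}
Clearly $S_R$ is injective. If $A(g,\zeta)$ is attached to $(k\cdot\lambda,\zeta)$, then $k\cdot\qq$ is the set of $Y\in\kk_\C$ such that $g(t)\cdot Y$ has subexponential growth. This determines $kQ$, so $S_C$ is injective.

Now let $A$ be a solution of type $x$. Since $K$ is connected, we can arrange that $A-A_x\in\cL^2$ without changing the initial value.

In the reading (R), write $A=A(g,y)$ with $g(0)=1$. As $\alpha\in L^2(dt)$, the path $g$ is tempered, so $A$ is attached to $y$. The orbit of $y$ contains a standard element $x'$. By Lemma \ref{lem:exist} for $x'$, the solution $A$ is of type $x'$. Lemma \ref{lem:type} gives $y\in\Orb$, and the initial value of $A$ is $S_R(y)$.

In the reading (C), write $A=A(g,\zeta)$ with $g(0)=1$. Here $\alpha=i\lambda+\epsilon$ with $\epsilon\in L^2(dt)$. We first find $k\in K$ such that $g(t)ke^{it\lambda}$ is tempered. Use the chart $Y\mapsto e^YQ$ of $K_\C/Q$, with $Y\in\uu^-$. In this chart, and as long as $|Y|\le1$, the curve $t\mapsto g(t)g(T)^{-1}Q$ satisfies
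\[
\dot Y=-[i\lambda,Y]+O(|\epsilon|),\qquad Y(T)=0 .
\]
Integrating backwards, we find constants $c,C,C',t_0>0$, independent of $T$, such that
\[
|Y(t)|\le C\int_t^Te^{-c(s-t)}|\epsilon(s)|\,ds\le C'\|\epsilon\|_{L^2([t,\infty))}\qquad(t_0\le t\le T).
\]
Let $kQ$ be a limit point of $g(T)^{-1}Q$, with $k\in K$. Then $g(t)k=e^{Y(t)}q(t)$ for $t\ge t_0$, where $Y(t)\to0$ and $q(t)\in Q$. The element $-\dot qq^{-1}$ is the $\qq$-component of $e^{-Y}\cdot\alpha$. So it equals $i\lambda+\epsilon'$, with $\epsilon'=O(|\epsilon|+|Y|)$. The path $q_1=qe^{it\lambda}$ satisfies $\dot q_1=-[i\lambda,q_1]-\epsilon'q_1$. Moreover $([i\lambda,q_1],q_1)\ge0$, because the matrices of $Q$ lie in the sum of the nonnegative eigenspaces of $\ad(i\lambda)$. Hence $\log|q_1(t)|\le\log|q_1(t_0)|+\int_{t_0}^t|\epsilon'|=o(t)$. This proves that $A$ is attached to $(k\cdot\lambda,\zeta)$.

Along some sequence $t\to\infty$, we have $g(t)\cdot\zeta\to\sigma$. Therefore $\zeta$ has real eigenvalues, and $k^{-1}\cdot\zeta$ has no component in the negative eigenspaces of $\ad(i\lambda)$. So $k^{-1}\cdot\zeta=\zeta_L+w$, where $w\in W$ and $\zeta_L$ commutes with $\lambda$ and has real eigenvalues. By Lemma \ref{lem:standard}(b), $(k\cdot\lambda,\zeta)\in M_{x'}$ for some standard $x'$ with elliptic part $\lambda$. As before, $A$ is of type $x'$, so $x'\in K\cdot x$ and $M_{x'}=M$. The initial value of $A$ is $S_C(k\cdot\lambda,\zeta)$.
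\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Put $F=S_R^{-1}\circ S_C$. If $S_C(m)=(\xi,a,b)$, then $F(m)=\xi+a$. So $F$ is a smooth equivariant bijection with $F_\pp=a$, and the solution $A_x$ shows that $F(\lambda,\zeta_0)=x$. It remains to prove that $F^*\Omega_\Orb$ is K\"ahler. The map $F$ is then a bijective immersion, hence a diffeomorphism.

Fix $m=p(g_1,w)$ and a solution $A$ attached to $m$. In both readings it has the form described in Lemma \ref{lem:exist}(a). Let $V\in T_mM$ be the image of $(X_0,w')\in\kk_\C\times W$, and choose $Y_0\in\g$ with $dF(V)=[Y_0,F(m)]$. Lemma \ref{lem:exist}(c) gives a variation $\delta A$ associated with $(X_0,w')$ in the reading (C). In the reading (R) it gives a variation $(-\partial_1Y,-\partial_2Y)$, where $Y\in\cB$ and $Y(0)=Y_0$.

These two variations coincide. Indeed, their difference $D$ is square integrable, solves the linearized equations and \eqref{eq:coulomb}, and its last three components vanish at $t=0$. Let $\Xi$ be the $\kk$-valued function such that $\Xi(0)=0$ and $-\nabla\Xi$ is the first component of $D$. By uniqueness for the linearized equations, $D=(-\nabla\Xi,[\Xi,\xi],[\Xi,a],[\Xi,b])$. Then \eqref{eq:coulomb} reads $\Delta\Xi=0$. So $|\Xi|$ is convex, vanishes at $0$ and is $O(\sqrt t)$. It follows that $\Xi=0$.

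Let $V'$ be a second tangent vector, with associated $Y'$ and $\delta'A$. In the reading (R), the equation $\partial_1\beta=0$ gives
\[
\frac d{dt}B(\beta,[Y,Y'])=-B(\delta\alpha,\delta'\beta)+B(\delta'\alpha,\delta\beta).
\]
The function $B(\beta,[Y,Y'])=-B(\delta\beta,Y')$ is square integrable and has an integrable derivative, so it tends to $0$. Therefore
\[
F^*\Omega_\Orb(V,V')=\int_0^\infty\bigl((\delta\kappa,\delta'\xi)-(\delta\xi,\delta'\kappa)+(\delta a,\delta'b)-(\delta b,\delta'a)\bigr)\,dt .
\]
In the reading (C), the integrand is $(i\delta\alpha,\delta'\alpha)+(i\delta\beta,\delta'\beta)$, and $(\delta\alpha,\delta\beta)$ depends $\C$-linearly on $(X_0,w')$. So $F^*\Omega_\Orb$ has type $(1,1)$, and $F^*\Omega_\Orb(V,JV)=\int|\delta A|^2$.

Suppose that $\delta A=0$. The $\pp_\C$-component of $V$ is $\delta\beta(0)=0$. Since $\partial_1X=0$, we have $X(t)=g(t)g_1^{-1}\cdot X_0$. This function is bounded, so $X_0\in g_1\cdot\qq$, and the component of $V$ tangent to $K\cdot\lambda$ vanishes as well. Thus $V=0$, and the form is positive definite.
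\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

From now on we only use the properties of $F$ listed in Theorem \ref{thm:kahler}. The K\"ahler form $\omega_1:=F^*\Omega_\Orb$ has the moment map $\xi:=F_\kk$. The quantities $B(F,F)=|a|^2-|\xi|^2$ and $\re B(\zeta,\zeta)=|a|^2-|b|^2$ are constant on $M$, equal to $|\sigma|^2-|\lambda|^2$ and $|\sigma|^2$ respectively. Hence
\begin{equation}\label{eq:norms}
|\xi|^2=|\lambda|^2+|b|^2,\qquad|\zeta|^2=|\sigma|^2+2|b|^2 .
\end{equation}

\subsection{A bounded potential}

The form $\omega_1-\omega$ has the moment map $\nu:=\xi-\eta$.

\begin{lem}\label{lem:gradient}
We have $|\nu|\le|b|$ on $M$.
\end{lem}

\begin{proof}
By equivariance, it suffices to consider points with $\eta=\lambda$. The gradient of the function $(\xi,\lambda)$ is $J\lambda_M$. It vanishes on the connected submanifold $\{\lambda\}\times L\cdot\zeta_0$. On this submanifold the function is therefore constant, equal to $(\lambda+n_\kk,\lambda)=|\lambda|^2$ by \eqref{eq:triple}. The function is nonincreasing along the flow $e^{-it\lambda}$, which makes every point with $\eta=\lambda$ converge to that submanifold. So $(\xi,\eta)\ge|\lambda|^2$, and $|\xi-\eta|^2\le|\xi|^2-|\lambda|^2=|b|^2$.
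\end{proof}

\begin{prop}\label{prop:potential}
There is a smooth $K$-invariant function $\rho$ on $M$ such that $\omega_1=\omega+dd^c\rho$ and $\mu_\rho=\nu$.
\end{prop}

\begin{proof}
We first work on $\tilde M=K_\C\times W$, with the form $\vartheta=p^*(\omega_1-\omega)$, and we still write $\nu$ for $\nu\circ p$. The group $K$ acts freely on $\tilde M$, with contractible quotient. If $\Theta$ is a connection form, then $\vartheta+d(\nu,\Theta)$ is closed and basic, so it has a basic primitive. Hence $\vartheta=d\varpi$, for an invariant real $1$-form $\varpi$ with $\varpi(X_{\tilde M})=-(\nu,X)$. The form $\varpi^{0,1}$ is $\bar\partial$-closed and $\tilde M$ is Stein. So $\varpi^{0,1}=\bar\partial(f+i\rho)$ with real functions $f$ and $\rho$, which we make $K$-invariant by averaging. Then $\varpi=df+d^c\rho$, so that $dd^c\rho=\vartheta$ and $\mu_\rho=\nu$. Two invariant functions with these properties differ by a pluriharmonic function of $w$ alone. By Lemma \ref{lem:gradient}, the left action of $K_\C$ satisfies
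\begin{equation}\label{eq:lipschitz}
|d\rho(Y_{\tilde M})|\le|Y|\,|b|\qquad(Y\in\kk_\C).
\end{equation}

It remains to make $\rho$ invariant under the structure group $ZU$ of \eqref{eq:p}. This group commutes with the left action of $K_\C$ and preserves $\vartheta$ and $\nu$. The closure $T$ of $\exp(\R\lambda)$ is a compact torus, central in $Z$. We average $\rho$ over $T$.

Let $z\in Z$. The function $z^*\rho-\rho$ is a $T$-invariant pluriharmonic function on $W$. It is a constant $\chi(z)$, because $\ad(i\lambda)$ is positive on $W$. The map $\chi:Z\to\R$ is a homomorphism, and $\chi(z)=\rho(gz^{-1},0)-\rho(g,0)$ for all $g$. For $Y$ in the Lie algebra of $Z$, \eqref{eq:lipschitz} gives
\[
|d\chi(Y)|\le|g\cdot Y|\ |b(p(g,0))| .
\]
Take $g=e^{-itn_\kk}$ and let $t\to+\infty$. The first factor stays bounded, because $Y$ commutes with the nilpotent part $\hat n$ of $\zeta_0$. The second factor is $e^{-t}|h|$. So $d\chi=0$. Since $Z$ is algebraic, it has finitely many components, and $\chi=0$.

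Now let $Y\in\uu$ satisfy $[i\lambda,Y]=cY$ with $c>0$. Let $Y^\sharp$ be the holomorphic vector field that it generates through the action of $U$. Since $\imath(Y^\sharp)\vartheta=0$, the function $f_Y=\partial\rho(Y^\sharp)$ is holomorphic. It is $K$-invariant, so it depends only on $w$. The $T$-invariance of $\rho$ gives $f_Y(e^{s\lambda}\cdot w)=e^{ics}f_Y(w)$ for $s\in\R$. On the other hand, in coordinates that diagonalize $\ad\lambda$, each monomial on $W$ is multiplied by $e^{-ic's}$ with $c'\ge0$. Hence $f_Y=0$. So $\rho$ is $U$-invariant, and it descends to $M$.
\end{proof}

\begin{prop}\label{prop:bounded}
The function $\rho$ is bounded on each of the sets $\{|\zeta|\le R\}$.
\end{prop}

\begin{proof}
It suffices to bound $\rho(\zeta):=\rho(\lambda,\zeta)$ for $\zeta=\zeta_L+w$, where $\zeta_L\in L\cdot\zeta_0$, $w\in W$ and $|\zeta|\le R$. Let $L_\sigma$ be the stabilizer of $\sigma$ in $L$. It is the complexification of $K\cap L_\sigma$. Note that $|b|\le|\zeta-\sigma|$. By \eqref{eq:lipschitz} and the polar decomposition,
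\begin{equation}\label{eq:move}
|\rho(g\cdot\zeta)-\rho(\zeta)|\le
\begin{cases}
C|\zeta|&\text{for $g$ in a compact subset of $L$,}\\
C|\zeta-\sigma|&\text{for $g$ in a compact subset of $L_\sigma$,}
\end{cases}
\end{equation}
where $C$ depends only on the compact subset.

The characteristic polynomial of $\zeta_L$ is fixed, so the semisimple part of $\zeta_L$ is a fixed polynomial in $\zeta_L$. It therefore lies in a compact subset of the orbit $L\cdot\sigma$, which is closed \cite{kr}. After acting by an element of a compact subset of $L$, we may assume that $\zeta=\sigma+l\cdot\hat n+w$ with $l\in L_\sigma$, and that $|l\cdot\hat n|+|w|\le R'$ for a constant $R'$ depending only on $R$.

Put $d_t=e^{-itn_\kk}$. The elements $l$ of the identity component of $L_\sigma$ for which $d_tld_t^{-1}$ is bounded for $t\ge0$ form a parabolic subgroup $Q'$, and $L_\sigma=(K\cap L_\sigma)Q'$. So we may also assume that $l\in Q'$. Then $l\cdot\hat n$ lies in the sum of the eigenspaces of $\ad(in_\kk)$ with eigenvalue at least $1$, and $|d_tl\cdot\hat n|\le R'e^{-t}$. In the rest of the proof, $C$ denotes constants independent of $\zeta$.

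We first treat the case $w=0$. By \eqref{eq:lipschitz}, for all $t\ge0$,
\[
|\rho(\sigma+l\cdot\hat n)-\rho(\sigma+d_tl\cdot\hat n)|\le CR',\qquad|\rho(\zeta_0)-\rho(\sigma+d_t\cdot\hat n)|\le C .
\]
Since $d_tl\cdot\hat n=(d_tld_t^{-1})\cdot(d_t\cdot\hat n)$, the second case of \eqref{eq:move} shows that $\rho(\sigma+d_tl\cdot\hat n)-\rho(\sigma+d_t\cdot\hat n)$ tends to $0$ as $t\to\infty$. Hence $|\rho(\sigma+l\cdot\hat n)-\rho(\zeta_0)|\le C(R'+1)$.

For general $w$, put $f(s,t)=\rho(e^{-is\lambda}d_t\cdot\zeta)$. Choose $\varepsilon>0$ so small that $e^{-is\lambda}d_t$ has norm at most $e^{-\varepsilon s}$ on $W$ whenever $0\le t\le\varepsilon s$. In this sector $|e^{-is\lambda}d_t\cdot\zeta-\sigma|\le2R'e^{-t}$, so $|df|\le CR'e^{-t}$ by \eqref{eq:lipschitz}. Integrating along the segments from $(0,0)$ to $(s,\varepsilon s)$ and from $(s,\varepsilon s)$ to $(s,0)$, we get $|f(s,0)-f(0,0)|\le CR'$. As $s\to\infty$, this becomes $|\rho(\sigma+l\cdot\hat n)-\rho(\zeta)|\le CR'$.
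\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:moser} with $\Phi=\eta$, $r=|\zeta|$ and
\[
\varphi_0=\tfrac14|\zeta|^2,\qquad\varphi_1=\rho,\qquad\varphi_2=\varphi_0+\varepsilon u,
\]
where $u$ is given by Lemma \ref{lem:barrier}. For small $\varepsilon>0$ we have $\omega_{\varphi_2}\ge\frac12\Omega_M$, so $\varphi_2$ is a potential. Hypothesis (1) follows from Proposition \ref{prop:bounded}, and hypothesis (2) from Lemma \ref{lem:barrier}.

We now check hypothesis (3). We have $\Phi_{\varphi_1}=\xi$, while $\Phi_{\varphi_0}$ and $\Phi_{\varphi_2}$ differ from $[b,a]$ by bounded maps. So $\Conv(m)$ stays within a fixed distance of the segment joining $\xi$ to $[b,a]$. By \eqref{eq:norms}, the function $\frac14|\zeta|^2-\frac12|\xi|^2$ is constant. Differentiating it at $m$ along $JX_M$, with $X=\xi(m)$, we obtain
\[
([b,a],\xi)=\omega_1(X_M,JX_M)\ge0 .
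\]
Every point of the segment therefore has norm at least $\frac12\min(|\xi|,|[b,a]|)$. By \eqref{eq:norms}, $|\xi|\to\infty$ as $|\zeta|\to\infty$. The same holds for $|[b,a]|=\frac12|[\zeta,\zeta^*]|$. Otherwise, since the eigenvalues of $\zeta$ are fixed, some limit point of $\zeta/|\zeta|$ would be a nonzero matrix that is both normal and nilpotent. This proves (3).

Theorem \ref{thm:moser} gives a $K$-equivariant symplectomorphism from $(M,\omega_1)$ onto $(M,\Omega_M)$ which pulls $\Phi_M$ back to $\xi$. Its composition with $F^{-1}$ is the required map $\Psi$.
\end{proof}

Corollaries \ref{cor:nilpotent} and \ref{cor:image} follow at once. In Corollary \ref{cor:elliptic}, only the last assertion needs a proof. For $(\eta,\zeta)\in M_\lambda$ we have
\[
\bigl(\Phi_{M_\lambda}(\eta,\zeta),\eta\bigr)=|\lambda|^2+\tfrac12([i\eta,\zeta],\zeta),
\]
which exceeds $|\lambda|^2$ unless $\zeta=0$. So the only point of $M_\lambda$ whose moment is a given $\eta\in K\cdot\lambda$ is $(\eta,0)$, and this point must be $\Psi(\eta)$.

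\end{document}
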